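# Counting perfect matchings in a random bipartite graph is hard on average

Claude

*Autonomous unpublished manuscript*

**Abstract.** The permanent is known to be hard on average when the matrix entries range over a field with more than $n$ elements. We prove average-case hardness for uniformly random $0/1$ matrices. Unless #W[1] has randomized fixed-parameter algorithms, no polynomial-time algorithm counts the perfect matchings of $G(n,n,1/2)$ with any constant success probability. In particular, this holds under the randomized Exponential Time Hypothesis. Under that hypothesis, we also rule out achieving relative error $n^{-a}$ on random matrices in time $f(a)n^{o(a/\log a)}$, which is tight up to the logarithm. One step of the proof is loosely analogous to hardness self-amplification by random low-rank updates, due to Couteau, Melissaris and Sajith.

## 1. Introduction

The permanent of $A\in\{0,1\}^{n\times n}$ is the number of perfect matchings in the corresponding bipartite graph. Computing it is #P-hard in the worst case [Val]. We ask whether it remains hard when $A$ is uniformly random.

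### Previous results

Lipton [Lip] proved average-case hardness for uniform matrices over $\mathbb F_p$ with $p>n+1$. After improvements by Gemmell and Sudan [GS] and Feige and Lund [FL], Cai, Pavan and Sivakumar [CPS] reached success probability $1/\mathrm{poly}(n)$ for sufficiently large $p$. Aaronson and Arkhipov [AA] treated exact computation with Gaussian entries.

These proofs interpolate a polynomial of degree at least $n$ along a curve, so each entry must take more than $n$ values. Replacing large entries by gadgets gives hard distributions on $0/1$ matrices, but these distributions are far from uniform.

For Erdős–Rényi graphs, worst-case to average-case reductions are known for counting subgraphs of fixed size [BBB, DLW]. More generally, polynomials of constant degree $d$ on the Boolean cube can be locally corrected from an error rate below $2^{-d-1}$ [ABPSS25]. These results give nothing at degree $n$.

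To my knowledge, no superpolynomial lower bound for the permanent of a uniform $0/1$ matrix was known under any standard worst-case assumption, even for algorithms that succeed with probability $1-1/\mathrm{poly}(n)$.

### New results

Let $\mu_j(X)$ be the number of $j$-edge matchings in the bipartite graph with matrix $X$.

An *oracle* is a randomized map $\mathcal O$ from $\{0,1\}^{N\times N}$ to integers in $[0,N!]$, using fresh coins on every call. It is *$(\alpha,\varepsilon)$-accurate at size $N$* if
$$\Pr_{A,\mathcal O}\big[\,|\mathcal O(A)-\operatorname{per}A|\le\varepsilon\, N!/2^N\,\big]\ge\alpha$$
for uniform $A$. Here $N!/2^N$ is the mean of the permanent. The remaining answers are arbitrary.

**Theorem 1.** Fix a rational $\alpha\in(0,1]$. There are a computable function $f$ and a randomized oracle algorithm with the following properties.

- Its input is $k\ge1$, an arbitrary $X\in\{0,1\}^{m\times m}$, and an integer $n\ge\max(f(k),m^{200})$.
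- It runs in time $f(k)n^c$, where $c$ is an absolute constant, and queries only the sizes $n,2n,\dots,(2k+1)n$.
- If the oracle is $(\alpha,n^{-10k})$-accurate at these sizes, it outputs $\mu_k(X)$ with probability at least $2/3$.

The randomized Exponential Time Hypothesis (rETH) says that, for some $\epsilon>0$, 3-SAT on $v$ variables has no randomized algorithm running in time $O(2^{\epsilon v})$.

**Corollary 2.** Let $\alpha>0$ be any constant, and let $A\in\{0,1\}^{n\times n}$ be uniform.

1. Suppose a randomized polynomial-time algorithm computes $\operatorname{per}A$ with probability at least $\alpha$ for all large $n$. Then every problem in #W[1] has a randomized fixed-parameter algorithm, and rETH is false.
2. Assume rETH, and let $f$ be computable. No randomized algorithm, given $A$ and an integer $a$, runs in time $f(a)n^{o(a/\log a)}$ and achieves relative error $n^{-a}$ with probability at least $\alpha$ for all $n\ge f(a)$.

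The algorithm of Jerrum, Sinclair and Vigoda [JSV] achieves relative error $n^{-a}$ in time $n^{O(a)}$ on every $0/1$ matrix. So part 2 is tight up to the factor $\log a$.

The reduction is parameterized. I do not prove #P-hardness under polynomial-time reductions, and I do not treat inverse-polynomial $\alpha$.

### Method

Couteau, Melissaris and Sajith [CMS] amplify weak solvers by moving between instances with random *low-rank updates*. Such an update changes the answer in a controlled way, and the Fourier spectrum of the resulting walk controls where the solver succeeds. They treat linear algebra and the parity of triangles. They do not consider the permanent.

Step 2 below is loosely analogous to their amplification. We use a low-rank update that preserves $0/1$ entries: resample a few rows and columns. The proof has four steps.

1. Under this update, the permanent is a polynomial of bounded degree in the resampled entries, up to a very small error (Section 3).
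2. The walk has no constant spectral gap. However, for every oracle and most choices of the rank, the pattern of its errors looks random to low-degree polynomials. Quantile regression then amplifies success probability $\alpha$ to nearly 1 (Section 4).
3. We extrapolate to matrices that contain $X$ as a block, and whose resampled rows, and likewise columns, are identical outside that block (Section 5).
4. At these matrices the polynomial is a linear combination of the numbers $\mu_j(X)$. Varying the matrix size separates them (Section 6).

Step 3 adapts the random subcubes, error reduction and geometrically weighted interpolating sets of [BSS, ABPSS24, ABPSS25]. Our values are only approximate, so we need versions with bounds on the coefficients, which we prove.

## 2. Notation

Fix $\alpha$ and $k$. Constants in $O(\cdot)$ and $\Omega(\cdot)$ may depend on both, and $o(1)$ refers to $n\to\infty$. All estimates are effective, so "$n$ is large" means $n\ge f(k)$ for a computable $f$. We assume this throughout. The exponent in $\operatorname{polylog}n$ may depend on $k$. Such a factor is at most $n^{0.01}$ for large $n$.

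Set
$$d=20k,\qquad r=n^{0.02},\qquad \xi=n^{-0.49d}.$$
Note that $n^{-10k}\le\xi$. Until the proof of Theorem 1, fix one size $N\in\{n,2n,\dots,(2k+1)n\}$. Write $(N)_s=N(N-1)\cdots(N-s+1)$, and write $\mathbf 1$ for an all-ones vector or matrix.

**Fourier analysis.** Norms and inner products on a cube $\{\pm1\}^C$ use the uniform probability measure. We write $x^T=\prod_{c\in T}x_c$, and $F^{\le d}$ for the part of $F$ of degree at most $d$. The noise operator $T_\beta$ multiplies $x^T$ by $\beta^{|T|}$. We use two standard hypercontractive inequalities [OD, Chapter 9]:
$$\mathbb E u^4\le 9^d\|u\|_2^4\quad\text{if }\deg u\le d,\qquad\qquad \|T_{1/2}\varphi\|_2\le\|\varphi\|_{5/4}. \tag{1}$$

**Subcubes.** Given $x\in\{\pm1\}^C$, a map $h:C\to[K]$ and $z\in\{\pm1\}^K$, define $x\circ z$ by $(x\circ z)_c=x_cz_{h(c)}$. If $q$ has degree at most $d$, then so does $z\mapsto q(x\circ z)$. Its value at $z=\mathbf 1$ is $q(x)$.

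**The normalized permanent.** For $B\in\{\pm1\}^{N\times N}$ and a uniform permutation $\pi$, put
$$G(B)=\frac{2^N}{N!}\operatorname{per}\frac{\mathbf 1+B}{2}=\mathbb E_\pi\prod_i(1+B_{i\pi(i)})=\sum_M\frac{B^M}{(N)_{|M|}}.$$
The sum is over all matchings $M\subseteq[N]^2$, including the empty one. We normalize the oracle in the same way, so that
$$\Pr\big[|\mathcal O(B)-G(B)|\le\xi\big]\ge\alpha.$$

## 3. The low-rank walk

A step of *rate* $\rho$ selects each row and each column independently with probability $\rho$. Let $I$ and $J$ be the selected rows and columns. The step resamples all entries in the *cross*
$$C=(I\times[N])\cup([N]\times J).$$
This update has rank at most $|I|+|J|$. Let $P_\rho$ be its Markov operator.

We choose $\rho$ uniformly from the powers of two in $[n^{-0.99},n^{-0.985}]$. There are $\Lambda=\Theta(\log n)$ of these rates. Call $(I,J)$ *admissible* if
$$n^{0.005}\le|I|,|J|\le r.$$
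By Chebyshev's inequality, this holds with probability $1-o(1)$.

Write $B=(x,b)$, where $x\in\{\pm1\}^C$ and the *background* $b$ consists of the other entries. Define
$$g(x,b)=\sum_{M:\,|M\cap C|\le d}\frac{B^M}{(N)_{|M|}}.$$
For each $b$, this is a polynomial of degree at most $d$ in $x$.

**Lemma 3.** If $(I,J)$ is admissible, then $\|G-g\|_2\le n^{-0.49}\xi$.

*Proof.* There are $(N)_s^2/s!$ matchings of size $s$, so their squared coefficients sum to $1/s!$.

List the edges of a uniform $s$-matching in random order. Any $d+1$ specified edges all lie in $C$ with probability at most $(2r/N)^{d+1}$. To see this, choose for each edge whether its row lies in $I$ or its column lies in $J$. Each of the $2^{d+1}$ resulting events has probability at most $(r/N)^{d+1}$.

By Parseval's identity,
$$\|G-g\|_2^2\le\sum_s\frac1{s!}\binom{s}{d+1}\Big(\frac{2r}N\Big)^{d+1}\le\frac{e\,2^{d+1}}{(d+1)!}\Big(\frac rN\Big)^{d+1}\le n^{-0.98(d+1)}.\qquad\square$$

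The next lemma takes the place of the spectral gap in [CMS].

**Lemma 4.** For every $F:\{\pm1\}^{N\times N}\to[-1,1]$ and every integer $D\ge1$,
$$\sum_T\widehat F(T)^2\Pr_{\rho,I,J}\big[1\le|T\cap C|\le D\big]\le 4^D/\Lambda .$$

*Proof.* Let $v(T)$ be the total number of rows and columns that meet $T$. Resampling annihilates $B^T$ in expectation unless $T\cap C=\emptyset$. Hence
$$P_\rho B^T=(1-\rho)^{v(T)}B^T.$$

Fix $\rho$, and let $Y\sim\mathrm{Bin}(v(T),\rho)$ count the selected rows and columns that meet $T$. If $1\le|T\cap C|\le D$, then $1\le Y\le2D$. Moreover,
$$\Pr[1\le Y\le 2D]\le4^D\,\mathbb E\big[2^{-Y}1_{Y\ge1}\big]=4^D\big((1-\rho/2)^{v(T)}-(1-\rho)^{v(T)}\big).$$
So, conditionally on $\rho$, the sum in the lemma is at most
$$4^D\big(\langle F,P_{\rho/2}F\rangle-\langle F,P_\rho F\rangle\big).$$
These differences telescope over the $\Lambda$ rates, and each inner product lies in $[0,1]$. $\square$

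## 4. Self-amplification

We decode by quantile regression [KB]. It tolerates a large majority of wrong values, provided their locations and signs are nearly uncorrelated with low-degree polynomials. Set
$$\eta=(\alpha/4)^2\,3^{-d-1}.$$

**Lemma 5.** Let $F=q+\Delta+\zeta$ be real functions on $\{\pm1\}^K$ with $\deg q\le d$, and let $S=\{\Delta=0\}$. Suppose that real numbers $\kappa\ge\alpha/2$ and $\theta$ satisfy
$$\|(1_S-\kappa)^{\le2d}\|_2\le\eta,\qquad\|(\operatorname{sgn}\Delta-\theta)^{\le d}\|_2\le2\eta,$$
where $\operatorname{sgn}0=0$. Then
$$\Phi(p)=\mathbb E|F-p|+\theta\,\mathbb Ep$$
attains a minimum over polynomials of degree at most $d$. Every minimizer satisfies $\|p-q\|_2\le2\|\zeta\|_1/\eta$.

*Proof.* Let $u=p-q$. Since $u^2$ has degree at most $2d$, (1) gives
$$\mathbb E[1_Su^2]\ge\kappa\|u\|_2^2-\eta\|u^2\|_2\ge(\kappa-3^d\eta)\|u\|_2^2\ge\tfrac\alpha4\|u\|_2^2.$$
Hölder's inequality gives $\mathbb E[1_Su^2]\le(\mathbb E[1_S|u|])^{2/3}(\mathbb Eu^4)^{1/3}$. Using (1) again,
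$$\mathbb E[1_S|u|]\ge(\alpha/4)^{3/2}3^{-d}\|u\|_2\ge3\eta\|u\|_2 .$$

At every point, $|\Delta-u|-|\Delta|\ge1_S|u|-u\operatorname{sgn}\Delta$. Therefore
$$\Phi(p)-\Phi(q)\ge\mathbb E[1_S|u|]-\langle\operatorname{sgn}\Delta-\theta,u\rangle-2\|\zeta\|_1\ge\eta\|u\|_2-2\|\zeta\|_1.$$
Since $\Phi$ is continuous, both claims follow. $\square$

A *seed* is a tuple $(I,J,b,\theta)$. We sample $I,J$ as in Section 3, the background $b$ uniformly, and $\theta$ uniformly from $\eta\mathbb Z\cap[-1,1]$.

**Proposition 6.** For every constant $\delta>0$ there is an algorithm $\mathcal A_0$ that takes a seed and a point $x\in\{\pm1\}^C$, makes $O(1)$ oracle calls, and has the following property. With probability at least $\gamma:=\alpha\eta/12$ over the seed, $(I,J)$ is admissible and
$$\Pr_{x,\text{ coins}}\big[\,|\mathcal A_0(x)-g(x,b)|\le O(\xi)\,\big]\ge1-\delta.$$

*Proof.* Let $D=2d$, and let $K$ be a large constant chosen below. The algorithm does the following.

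1. Choose $h:C\to[K]$ uniformly.
2. Query $F(z)=\mathcal O(x\circ z,b)$ for every $z\in\{\pm1\}^K$.
3. Minimize $\Phi$ by linear programming, and output $p(\mathbf 1)$ for a minimizer $p$. Output $0$ if there is none.

*The error pattern.* For a call on $B$, put $\Delta=\mathcal O(B)-G(B)$ if this difference exceeds $\xi$ in absolute value. Otherwise put $\Delta=0$. Averaging over the oracle's coins, define
$$f_1(B)=\Pr[\Delta=0],\qquad f_2(B)=\mathbb E\operatorname{sgn}\Delta.$$
These functions do not depend on the seed, and $\mathbb Ef_1\ge\alpha$.

Let $\bar f_i=\mathbb E_xf_i(x,b)$. Let $F_1(z)$ and $F_2(z)$ be the values of $1_{\Delta=0}$ and $\operatorname{sgn}\Delta$ in the call indexed by $z$. Put
$$V=\sum_{i=1}^2\|(F_i-\bar f_i)^{\le D}\|_2^2.$$
We claim that, over a random seed, uniform $x$ and all coins,
$$\mathbb EV\le2\Big(\frac{(K+1)^D}{2^K}+\frac{4^D}\Lambda+\frac{(D+1)(2D+1)}K\Big). \tag{2}$$

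Condition on everything except the oracle's coins. The variables $F_i(z)-f_i(x\circ z,b)$ are then independent, with mean zero and variance at most 1. Each Fourier coefficient of this difference has mean zero and variance at most $2^{-K}$. There are at most $(K+1)^D$ coefficients of degree at most $D$. This accounts for the first term of (2).

Next let $\operatorname{odd}(T)$ be the set of indices in $[K]$ with an odd number of $h$-preimages in $T\cap C$. Then
$$f_i(x\circ z,b)-\bar f_i=\sum_{T:\,T\cap C\ne\emptyset}\widehat f_i(T)\,B^T\,z^{\operatorname{odd}(T)}.$$
The matrix $B=(x,b)$ is uniform and independent of $I,J,h$. By orthogonality of the $B^T$, the expected squared norm of the part of degree at most $D$ in $z$ is
$$\sum_T\widehat f_i(T)^2\Pr\big[T\cap C\neq\emptyset,\ |\operatorname{odd}(T)|\le D\big].$$
By Lemma 4, the case $|T\cap C|\le D$ contributes at most $4^D/\Lambda$.

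If $|T\cap C|>D$, reveal $h$ on $T\cap C$ one element at a time. The number of odd indices changes by $\pm1$ at each step. Suppose it ends at most $D$. Then one of the last $D+1$ steps is a decrease, starting from a value at most $2D+1$. Each step is such a decrease with probability at most $(2D+1)/K$. This proves (2).

*Choosing the seed.* Choose $K$ so that $\mathbb EV\le\alpha\delta\eta^2/16$ for large $n$. Consider three conditions on $(I,J,b)$:

- $\bar f_1\ge\alpha/2$. This holds with probability at least $\alpha/2$, since $\bar f_1\le1$ has mean at least $\alpha$.
- $\mathbb E[V\mid I,J,b]\le\delta\eta^2/2$. This fails with probability at most $\alpha/8$.
- $(I,J)$ is admissible and $\mathbb E_x|G(x,b)-g(x,b)|\le\delta\xi/2$. By Lemma 3, this fails with probability $o(1)$.

All three hold with probability at least $\alpha/4$. Given $(I,J,b)$, we have $|\theta-\bar f_2|\le\eta$ with probability at least $\eta/3$. So all four conditions hold with probability at least $\gamma$.

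*Decoding.* Fix such a seed. Each $x\circ z$ is uniform. By Markov's inequality, with probability at least $1-\delta$ we have both
$$V\le\eta^2\qquad\text{and}\qquad\mathbb E_z|(G-g)(x\circ z,b)|\le\xi.$$
In that event Lemma 5 applies with $q(z)=g(x\circ z,b)$, $\kappa=\bar f_1$ and $\|\zeta\|_1\le2\xi$. Hence
$$|p(\mathbf 1)-g(x,b)|\le2^{K/2}\|p-q\|_2\le2^{K/2}\cdot4\xi/\eta.\qquad\square$$

## 5. From random crosses to planted crosses

Let $q$ have degree at most $d$ on $\{\pm1\}^K$, for any $K\ge d$. Let $\bar q(w)$ be its mean over the points with exactly $w$ minus signs. A product of $j$ distinct variables $(1-z_i)/2$ has mean $(w)_j/(K)_j$ on these points. So $\bar q$ is a polynomial of degree at most $d$, with $\bar q(0)=q(\mathbf 1)$.

For an integer $0\le w_0\le K-d$, Lagrange interpolation gives
$$q(\mathbf 1)=\sum_{i=0}^d\ell_i\,\bar q(w_0+i),\qquad\sum_i|\ell_i|\le\sum_i\frac{K^d}{i!\,(d-i)!}\le K^d, \tag{3}$$
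where $\ell_i=\prod_{j\ne i}(w_0+j)/(j-i)$.

Put $Q=2^{4d}$ and $\delta=(3Q^2)^{-10}$. For the rest of this section, fix a seed satisfying the conclusion of Proposition 6 with this $\delta$.

**Lemma 7.** There is an algorithm $\mathcal A_1$, making $\operatorname{polylog}n$ calls to $\mathcal A_0$, such that
$$\Pr_{x,\text{ coins}}\big[\,|\mathcal A_1(x)-g(x,b)|\le\xi\operatorname{polylog}n\,\big]\ge1-1/n.$$

*Proof.* Suppose an algorithm has error greater than $\tau$ on input $x$ with probability $\varphi(x)$, where $\mathbb E\varphi\le\delta$. We construct a better one.

Choose $h:C\to[4d]$ uniformly. Apply (3) to $z\mapsto g(x\circ z,b)$ with $K=4d$ and $w_0=d$, using the given algorithm for each value. If all calls succeed, the error is at most $(4d)^d\tau$.

At most $Q$ points $z$ are used. For each of them, $x\circ z$ flips the coordinates of $x$ independently, with a probability in $[1/4,1/2]$. So some call fails with probability at most $\sum_zT_{\beta(z)}\varphi(x)$, where each $\beta(z)\in[0,1/2]$.

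Take the median of three independent runs. By (1), its failure probability for uniform $x$ is at most
$$3\Big\|\sum_zT_{\beta(z)}\varphi\Big\|_2^2\le3Q^2\|T_{1/2}\varphi\|_2^2\le3Q^2(\mathbb E\varphi)^{8/5}\le(\mathbb E\varphi)^{3/2}.$$

Start from $\mathcal A_0$ and repeat this construction $O(\log\log n)$ times. Each repetition multiplies the error and the number of calls by $O(1)$. $\square$

We next interpolate the value at $\mathbf 1$ from points that are very nearly balanced. The bound on the coefficients is essential: its exponent $0.286d$ must be smaller than the exponent $0.49d$ in $\xi$.

**Lemma 8.** In time $O(\operatorname{polylog}n)$, one can construct a probability distribution $\omega$ on a set $E$ of size $O(\log n)$, a set $\mathcal P\subseteq\{\pm1\}^E$ of size $\operatorname{polylog}n$, and rationals $(\lambda_z)_{z\in\mathcal P}$ such that:

1. $q(\mathbf 1)=\sum_z\lambda_zq(z)$ whenever $\deg q\le d$;
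2. $\sum_z|\lambda_z|=O(n^{0.286d})$;
3. $|\mathbb E_{i\sim\omega}z_i|\le n^{-0.26}$ for every $z\in\mathcal P$.

*Proof.* Let
$$R=(2d)^{10},\qquad K=2dR=R^{1.1},\qquad L=\lceil\log_Rn^{0.26}\rceil.$$
Let $E=[L]\times[K]$, viewed as $L$ blocks, and take $\omega(l,j)$ proportional to $R^{L-l}$. Define
$$s_0(z)=0,\qquad s_l(z)=Rs_{l-1}(z)+\sum_jz_{l,j}.$$

For $l=0,\dots,L$ we construct an identity as in item 1, with $\sum|\lambda_z|\le K^{dl}$ and at most $(KL+1)^d$ points. Each point will equal $\mathbf 1$ on the blocks after $l$ and satisfy $-2d\le s_l(z)\le0$. For $l=0$, use the single point $\mathbf 1$.

Given the identity for $l-1$, expand each term $q(z)$ by applying (3) in block $l$, with
$$w_0=\big(K+Rs_{l-1}(z)\big)/2.$$
This is an integer in $[0,K/2]$. A new point with $w_0+i$ minus signs in block $l$ has $s_l=-2i$, as required. The sum of absolute coefficients grows by a factor of at most $K^d$. The number of points grows by a factor of at most $2^K$.

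To reduce the number of points, minimize $\sum|\lambda_z|$ over the points just obtained, subject to $\sum_z\lambda_zz^T=1$ for all $|T|\le d$. This is a feasible linear program with at most $(KL+1)^d$ equations and coefficients $\pm1$. A basic optimal solution has at most that many nonzero entries. It can be found in time polynomial in the size of the program.

At the end, $\sum|\lambda_z|\le R^{1.1dL}=O(n^{0.286d})$, and
$$|\mathbb E_{i\sim\omega}z_i|=\frac{|s_L(z)|}{K\sum_lR^{L-l}}\le\frac{2d}{KR^{L-1}}=R^{-L}\le n^{-0.26}.\qquad\square$$

Let $X\in\{0,1\}^{I\times J}$. Let $y$ consist of a sign $y_i$ for each row $i\notin I$ and a sign $y'_j$ for each column $j\notin J$. Define the *planted cross* $x(X,y)$ by
$$x_{ij}=\begin{cases}2X_{ij}-1&i\in I,\ j\in J,\\ y_i&i\notin I,\ j\in J,\\ y'_j&i\in I,\ j\notin J.\end{cases}$$
Outside the block $I\times J$, the rows in $I$ are identical, and so are the columns in $J$.

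**Lemma 9.** For every $X$, using $\operatorname{polylog}n$ oracle calls, we can compute $g(x(X,y),b)$ to within $n^{-4k}$, with probability $1-o(1)$ over uniform $y$ and the coins. The $o(1)$ is uniform in $X$.

*Proof.* Put $x=x(X,y)$. Choose $h:C\to E$ with independent values drawn from $\omega$, and output
$$\sum_{z\in\mathcal P}\lambda_z\,\mathcal A_1(x\circ z).$$
If every call succeeds, the error is at most
$$n^{0.286d}\,\xi\operatorname{polylog}n=n^{-4.08k}\operatorname{polylog}n\le n^{-4k}.$$

Fix $z\in\mathcal P$ and let $\beta=\mathbb E_{i\sim\omega}z_i$. Given $y$, the entries of $x\circ z$ are independent, with means $\beta x_c$. Let $\nu$ be the density of $x\circ z$ with respect to the uniform measure, after averaging over $y$.

This density factors over the entries of $I\times J$, the rows outside $I$, and the columns outside $J$. The factor for an entry of $I\times J$ has second moment $1+\beta^2$. An outside row or column with $a\le r$ cross entries $t_1,\dots,t_a$ has the factor
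$$\tfrac12\prod_i(1+\beta t_i)+\tfrac12\prod_i(1-\beta t_i).$$
Its second moment is
$$\sum_{j\text{ even}}\binom aj\beta^{2j}\le\cosh(a\beta^2)\le\exp(r^2\beta^4/2).$$
Since $|\beta|\le n^{-0.26}$, $r=n^{0.02}$ and $N=O(n)$, we obtain
$$\|\nu\|_2^2\le\exp(r^2\beta^2+Nr^2\beta^4)=O(1).$$

Let $\varphi$ be the failure probability of $\mathcal A_1$ as a function of its input. The call indexed by $z$ fails with probability
$$\langle\nu,\varphi\rangle\le\|\nu\|_2(\mathbb E\varphi)^{1/2}=O(n^{-1/2}).$$
A union bound over $\mathcal P$ completes the proof. $\square$

## 6. Recovering the number of matchings

Define
$$Z(b)=\prod_{i\notin I,\ j\notin J}(1+b_{ij}/N).$$
The next lemma is a second-moment calculation in the spirit of Janson's lognormal limit law for perfect matchings [Jan].

**Lemma 10.** Let $(I,J)$ be admissible. There are numbers $c_j=c_j(b,y)$, independent of $X$, such that
$$g(x(X,y),b)=\sum_{j=0}^dc_j\,\mu_j(X). \tag{4}$$
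For uniform $b,y$, and uniformly over admissible $(I,J)$,
$$\mathbb E_{b,y}\sum_{j=0}^d\big((N/2)^jc_j-Z\big)^2=o(1). \tag{5}$$

*Proof.* Extend $\mu_j$ to real matrices by $\mu_j(Y)=\sum_{|M|=j}Y^M$, summing over matchings.

Group the matchings in the definition of $g$ by their intersection with $I\times J$. The rows in $I$, and the columns in $J$, are identical outside this block. So the sum over the remaining edges depends only on the size $j$ of the intersection. Thus
$$g(x(X,y),b)=\sum_{j=0}^da_j\,\mu_j(2X-\mathbf 1),$$
where
$$a_j=\sum_{M,U,U'}\frac{(|J|-j)_{|U|}\,(|I|-j)_{|U'|}}{(N)_{j+|M|+|U|+|U'|}}\;b^M\,y^U\,(y')^{U'}.$$
Here $M$ is a matching in the background. The set $U$ consists of the outside rows matched into $J$, and $U'$ consists of the outside columns matched into $I$. Both avoid the vertices of $M$, and $|U|+|U'|\le d-j$. Distinct triples give distinct characters of $(b,y)$.

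We show that $\|N^ja_j-Z\|_2=o(1)$. Since $(N-t)(t+1)\ge N$ for $0\le t<N$,
$$\frac1{(N)_{s+i}}\le\frac{(s+d)^d}{(N)_s\,N^i}\qquad\text{for }0\le i\le d,\ s+i\le N. \tag{6}$$

Fix the sizes of $M,U,U'$, and put $s=|M|$ and $t=|U|+|U'|$. There are at most $(N)_s^2N^t/s!$ such triples. By (6), each has coefficient at most $r^t(s+d)^d/((N)_sN^t)$ in $N^ja_j$. Their squared coefficients therefore sum to at most
$$\Big(\frac{r^2}N\Big)^t\,\frac{(s+d)^{2d}}{s!}.$$
The series in $s$ converges, so the terms with $t\ge1$ have total squared norm $O(r^2/N)=o(1)$.

The terms with $t=0$ form the function
$$a^*=\sum_M\frac{N^j\,b^M}{(N)_{j+|M|}}.$$
For each fixed $s$, the background has $(1+o(1))N^{2s}/s!$ matchings of size $s$. Each has coefficient $(1+o(1))N^{-s}$ in $a^*$ and coefficient $N^{-s}$ in $Z$. So the degree-$s$ contributions to $\|a^*\|_2^2$ and to $\langle a^*,Z\rangle$ both tend to $1/s!$.

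By (6), both contributions are at most $(s+d)^{2d}/s!$. Hence $\|a^*\|_2^2$ and $\langle a^*,Z\rangle$ both tend to $e$. Also,
$$\|Z\|_2^2=(1+N^{-2})^{(N-|I|)(N-|J|)}\to e.$$
It follows that $\|a^*-Z\|_2\to0$, and so $\|N^ja_j-Z\|_2=o(1)$.

Finally,
$$\mu_j(2X-\mathbf 1)=\sum_{i\le j}2^i(-1)^{j-i}\,t_{ij}\,\mu_i(X),$$
where $t_{ij}$ counts the extensions of an $i$-matching to a $j$-matching in $I\times J$. We have $t_{ii}=1$ and $t_{ij}\le r^{2(j-i)}$. This gives (4) with
$$c_i=2^i\sum_{j=i}^d(-1)^{j-i}t_{ij}\,a_j.$$
Since $\|N^ja_j\|_2=O(1)$, we get $\|(N/2)^ic_i-N^ia_i\|_2=O(r^2/N)$. This proves (5). $\square$

Call a seed *good* if:

- it satisfies the conclusion of Proposition 6, with the $\delta$ of Section 5;
- $|\log Z(b)|\le1+2/\sqrt\gamma$;
- $\mathbb E_y\sum_j((N/2)^jc_j-Z)^2\le\sqrt{\epsilon_n}$, where $\epsilon_n=o(1)$ is the bound in (5).

The number $\log Z$ differs by at most 1 from $\sum b_{ij}/N$, which has mean zero and variance at most 1. So the second condition fails with probability at most $\gamma/4$. For admissible $(I,J)$, the third fails with probability $o(1)$ by Markov's inequality. A random seed is therefore good with probability at least $\gamma/2$.

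### Proof of Theorem 1

*Step 1: counting with good seeds.* Suppose we have a good seed for each size $N=tn$, where $t=1,\dots,2k+1$. We show how to compute $(\mu_0(X),\dots,\mu_k(X))$ for any $X\in\{0,1\}^{m\times m}$.

Admissibility gives $|I|,|J|\ge\max(m,2k)$. So we can pad $X$ with zeros to fill $I\times J$. For $0\le i\le2k$, let $X_i$ be the matrix of a graph consisting of $i$ disjoint edges.

For each $t$, sample one $y$. With this $y$, apply Lemma 9 to $X$ and to $X_0,\dots,X_{2k}$. Write $c_j^{(t)}$ and $Z_t$ for the quantities at size $tn$. With probability $1-o(1)$, all evaluations are accurate to within $n^{-4k}$, and
$$W_{tj}:=n^jc_j^{(t)}=(2/t)^j\,(Z_t+o(1))\qquad(0\le j\le d).$$
Assume that this event holds.

Since $\mu_j(X_i)=\binom ij$, binomial inversion of (4) gives $c_j^{(t)}$ to within $O(n^{-4k})$ for each $j\le2k$. We thus obtain a square matrix $\widetilde W$ with
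$$\widetilde W_{tj}=W_{tj}+O(n^{-2k})\qquad(1\le t\le2k+1,\ 0\le j\le2k).$$
Up to an error $o(1)$, this is the Vandermonde matrix on the distinct nodes $2/t$, with row $t$ multiplied by $Z_t=\Theta(1)$. Hence $\widetilde W$ is invertible and $\|\widetilde W^{-1}\|=O(1)$.

Put $w_j=\mu_j(X)/n^j$. Then
$$0\le w_j\le(m^2/n)^j\le n^{-0.99j}.$$
By (4), the value $v_t$ computed for $X$ satisfies
$$v_t=\sum_{j=0}^dW_{tj}w_j+O(n^{-4k})=\sum_{j=0}^{2k}\widetilde W_{tj}w_j+O(n^{-1.9k}).$$
So $\widetilde W^{-1}v$ gives $w_0,\dots,w_{2k}$ to within $O(n^{-1.9k})$. For $j\le k$, multiplying by $n^j$ and rounding gives $\mu_j(X)$ exactly.

Repeat this $O(\log n)$ times with the same seeds, and take the most frequent vector. The resulting program errs with probability at most $1/n$ on every input $X$.

*Step 2: selecting the correct answer.* Sample a sufficiently large constant number of tuples of seeds. Each tuple consists entirely of good seeds with probability at least $(\gamma/2)^{2k+1}$. So with probability at least $0.9$, at least one tuple does.

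Each tuple defines a program as in Step 1, which outputs the zero vector if a step is undefined. We eliminate wrong programs by downward self-reducibility, a standard device (see [Hir]).

For an edge $(i,j)$ of a matrix $Y$, let $Y'$ be obtained by deleting that edge. Let $Y''$ be obtained by zeroing row $i$ and column $j$. With $\mu_{-1}=0$,
$$\mu_l(Y)=\mu_l(Y')+\mu_{l-1}(Y'')\qquad(0\le l\le k). \tag{7}$$

Run every program on $X$. While two remaining programs disagree on $X$, set $Y=X$ and proceed as follows.

- If $Y=0$, the answer is known. Discard a program that got it wrong.
- Otherwise choose an edge of $Y$ and run both programs on $Y'$ and $Y''$. If a program's recorded answers violate (7), discard it.
- If neither violates (7), the programs disagree on $Y'$ or on $Y''$. Continue with that matrix and those recorded answers.

The number of edges decreases at each step. So a program is discarded within $m^2+1$ steps, and the whole procedure makes $O(m^2)=o(n)$ program calls.

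With probability $1-o(1)$, a fixed program with good seeds answers all its calls correctly, and is then never discarded. When the remaining programs agree, we output their common value of $\mu_k(X)$. It is correct with probability at least $0.9-o(1)\ge2/3$.

*Running time.* There are $O(m^2\operatorname{polylog}n)$ oracle calls, on matrices of size $O(n)$. The linear programs have constant or polylogarithmic dimension. All numbers have $O(n\operatorname{polylog}n)$ bits. Sampling from the rational distributions above with fair coins adds negligible error. Since each polylogarithmic factor is at most $n^{0.01}$ for $n\ge f(k)$, the total time is $f(k)n^c$ with $c$ absolute. $\square$

### Proof of Corollary 2

We use the following theorem of Curticapean and Marx [CM, Theorem 1.2]. Counting $k$-matchings in bipartite graphs on $m$ vertices is #W[1]-hard. Under ETH, it cannot be done in time $f(k)m^{o(k/\log k)}$ for any computable $f$. The second statement is proved by a reduction from 3-SAT, so it also holds for randomized algorithms under rETH.

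We may decrease $\alpha$ to make it rational. We may also clip the outputs of an algorithm to $[0,N!]$ and round them to integers, which at most doubles their error.

For part 1, the algorithm is $(\alpha,0)$-accurate at all large sizes. Theorem 1 then counts $k$-matchings in randomized time $f'(k)m^{c'}$, with $f'$ computable and $c'$ independent of $k$. Both conclusions follow.

For part 2, take $a=10k+1$. By Markov's inequality, $\operatorname{per}A\le(2/\alpha)N!/2^N$ with probability at least $1-\alpha/2$. So the rounded algorithm is $(\alpha/2,\,4N^{-a}/\alpha)$-accurate at each size $N\ge f(a)$. If $N\ge n\ge4/\alpha$, then $4N^{-a}/\alpha\le n^{-10k}$. Theorem 1 now counts $k$-matchings in randomized time $f'(k)m^{o(k/\log k)}$, contradicting rETH. $\square$
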